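\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title[Strange Attractors for the Critical QG]{Strange Attractors and Universal Dynamics for the Critically Dissipative Quasi-Geostrophic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critically dissipative quasi-geostrophic equation, forced periodically in time on four Fourier modes, reproduces any finite dimensional dissipative dynamics on an invariant manifold that attracts all solutions. In particular there are such forces for which an open and dense set of solutions converges to a hyperbolic strange attractor. The same holds for the 2D Navier--Stokes equations.
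\end{abstract}

\maketitle

\section{Introduction}

The temperature on the boundary of a rapidly rotating, stratified fluid with Ekman pumping is modeled by the critically dissipative quasi-geostrophic (QG) equation. On the torus $\T^2=(\R/2\pi\mathbb Z)^2$ it is the case $\gamma=1$ of
\begin{equation}\label{eq:QG}
\partial_t\theta+u\cdot\nabla\theta+\Lambda^\gamma\theta=f,\qquad u=\nabla^\perp\Lambda^{-\gamma}\theta,
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(\partial_{x_2},-\partial_{x_1})$. The case $\gamma=2$ is the vorticity form of the 2D Navier--Stokes equations. We treat the two cases together.

Mathematical interest in the QG equation goes back to Constantin, Majda and Tabak \cite{CMT}. Global regularity in the critical case is due to Caffarelli and Vasseur \cite{CV} and to Kiselev, Nazarov and Volberg \cite{KNV}. Friedlander, Pavlovi\'c and Vicol \cite{FPV} extended it to the forced equation, and deduced that a linearly unstable steady state is nonlinearly unstable in $L^2$. Related theorems are known for the Navier--Stokes equations \cite{FPS}, the 2D Euler equations \cite{L} and the supercritical QG equation \cite{BD}. Constantin, Tarfulea and Vicol \cite{CTV} showed that the forced critical equation has a finite dimensional global attractor.

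An instability theorem says that solutions leave a laminar state, but not where they go. They might settle on another laminar state. Kolmogorov asked whether at large Reynolds number all stable regimes are instead of large dimension (see \cite{AK}), and Ruelle and Takens \cite{RT} proposed that they are strange attractors. The rigorous construction of such attractors in hydrodynamics is among the problems of Yudovich \cite{Yu}.

Chaos has been established for several related systems. These include parabolic equations with designed nonlinearities \cite{Po} or with periodic kicks near a Hopf bifurcation \cite{LWY}, the Oberbeck--Boussinesq model with designed coefficients and sources \cite{Va}, and the Kuramoto--Sivashinsky equation, with computer assistance \cite{WZ}. They also include the Euler equations on specially constructed manifolds of high dimension \cite{T,TL}, and stochastically forced Galerkin truncations of the 2D Navier--Stokes equations \cite{BP}. We know of no proof that \eqref{eq:QG} itself has a strange attractor for some smooth force, for either value of $\gamma$.

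The main result of this paper is that for time periodic forces the long time behavior of \eqref{eq:QG} can be prescribed at will, for all initial data at once. Given an embedding $g$ of a ball of $\R^n$ into itself, we find a force on four fixed Fourier modes whose period map has an $n$ dimensional invariant manifold that attracts every solution. The dynamics on this manifold is $C^1$ close to $g$. It follows that for some forces the only stable regime is a uniformly hyperbolic strange attractor, of dimension as large as we please. We also obtain a bounded, statistically homogeneous random force of mean zero under which every solution is almost surely unstable, both linearly and nonlinearly in $L^2$.

Our starting point is the theorem of Agrachev and Sarychev \cite{AS} that four modes suffice to steer \emph{one} solution of the 2D Navier--Stokes equations. We use it in the short time form found in \cite{GHM}. To prescribe dynamics we must steer \emph{all} solutions with one force, a problem studied for ordinary differential equations in \cite{AS2}. Two ingredients make this possible. First, the linearizations of \eqref{eq:QG} about Kolmogorov flows generate every linear map. Their commutators act as an artificial dispersion, and resonance with this dispersion isolates any chosen pair of modes. Selection by resonance is borrowed from quantum control, cf.~\cite{CMSB}. Second, finitely many coordinates of the solution can be stored for an arbitrarily long time by a force of bounded size, while the dissipation removes large data. This makes the attraction global.

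Our forces are large and are designed for the purpose. We do not obtain time independent or white-in-time forces, and those problems are left open. Nor do we address the question, recalled in \cite{FPV}, of instability in $L^2$ for the 3D Euler equations.

\subsection*{Organization of the paper}
In Section~\ref{sec:form} we fix notation and state the results. In Section~\ref{sec:lin} we study the linearized operators and the maps they generate. In Section~\ref{sec:main} we bring in the nonlinearity and prove the approximation result, Theorem~\ref{thm:approx}. In Section~\ref{sec:global} we make the approximation global and prove the remaining results.

\section{Notation and formulation of the results}\label{sec:form}

Throughout, $\gamma\in\{1,2\}$. Functions on $\T^2$ have zero mean, and are real apart from the exponentials $e_k=e^{ik\cdot x}$. We write $\|\theta\|_s=\|\Lambda^s\theta\|_{L^2}$, with inner product $\langle\cdot,\cdot\rangle_s$. The phase space is $H=H^3$, with norm $\|\cdot\|=\|\cdot\|_3$ and closed balls $B_R$. The Fr\'echet space of smooth functions is $\DD$; its bounded sets are relatively compact. Let
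\[
V_k=\operatorname{span}\{\cos k\cdot x,\ \sin k\cdot x\},\qquad k\in\mathbb Z^2\setminus\{0\},
\]
and
\[
N(a,b)=-\nabla^\perp\Lambda^{-\gamma}a\cdot\nabla b,\qquad L_hv=N(h,v)+N(v,h).
\]
Then \eqref{eq:QG} reads $\partial_t\theta=N(\theta,\theta)-\Lambda^\gamma\theta+f$, and its linearization about $\theta$ is $\partial_tv=L_\theta v-\Lambda^\gamma v$.

\begin{definition}
A \emph{control} of duration $T$ is a force $f\in C_c^\infty\big((0,T);V_{(1,0)}\oplus V_{(1,1)}\big)$. We denote by $P_f$ the map $\theta(0)\mapsto\theta(T)$, and by $S_T$ this map when $f=0$.
\end{definition}

A control extends to a smooth $T$-periodic force, whose period map is $P_f$. Concatenation of controls corresponds to composition of maps.

We use two known facts, both classical for $\gamma=2$. First, for smooth $f$ and $\theta(0)\in H$ there is a unique global solution in $C([0,\infty);H)$, and it is smooth for $t>0$. For $\gamma=1$ this follows from the local theory and \cite[Lemma 5.1]{FPV}. The proof of that lemma uses only the suprema of $f$ and $\nabla f$; the time dependent statement is recorded in \cite[Lemma 2.5]{Yz}. Second, the unforced equation is regularizing from $L^2$:
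\begin{equation}\label{eq:smoothing}
\sup\{\|S_t\theta\|:\ \theta\in H,\ \|\theta\|_0\le R\}<\infty\qquad\text{for all }t,R>0 .
\end{equation}
See \cite{CV}, and \cite{CCV,CTV} for the periodic setting. We also have the energy inequality
\begin{equation}\label{eq:energy}
\|\theta(t)\|_0\le e^{-t}\|\theta(0)\|_0+\int_0^te^{-(t-s)}\|f(s)\|_0\,ds .
\end{equation}

Let $\mathcal S$ be the set of maps $F:\DD\to\DD$ whose directional derivatives $d^jF(\theta;v_1,\dots,v_j)$, $j\ge0$, exist and are jointly continuous. We give it the topology of uniform convergence of each $d^jF$ on compact subsets of $\DD^{j+1}$. The usual energy estimates show that $P_f\in\mathcal S$.

\begin{theorem}\label{thm:approx}
For every $\delta>0$, the maps $P_f$ given by controls of duration less than $\delta$ are dense in $\mathcal S$.
\end{theorem}

Our main result is the following. Here $\BB$ is the closed unit ball of $\R^n$.

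\begin{theorem}\label{thm:main}
Let $n\ge1$, let $g$ be a smooth embedding of $\BB$ into its interior, and let $\eps>0$. There exist a control $f$, a $C^1$ embedding $\iota:\BB\to H$, and an embedding $\tilde g$ of $\BB$ into its interior, such that
\begin{enumerate}
\item $\|\tilde g-g\|_{C^1}<\eps$ and $P_f\circ\iota=\iota\circ\tilde g$;
\item for every $\theta\in H$ there are $j_0\ge0$ and $\xi\in\BB$ with
\[
\|P_f^{\,j_0+j}\theta-\iota(\tilde g^{\,j}\xi)\|\le e^{-j}\qquad\text{for all }j\ge0.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:strange}
For every $m\ge1$ there is a control $f$ such that $P_f$ has a uniformly hyperbolic attractor with $m$ dimensional unstable manifolds, whose basin is open and dense in $H$. The attractor is conjugate to a product of $m$ Plykin attractors. In particular $P_f$ has positive topological entropy, and no periodic solution is asymptotically stable.
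\end{corollary}

The last result concerns random forces. Given a control $f$ of duration $T$, and independent uniformly distributed points $a_0,a_1,\ldots$ of $\T^2$, consider the force
\begin{equation}\label{eq:random}
f(t-jT,\,x-a_j),\qquad jT\le t<(j+1)T .
\end{equation}
It is smooth and bounded, its expectation is zero, and its law is invariant under spatial translations.

\begin{theorem}\label{thm:random}
There are a control $f$ and $\delta>0$ with the following property. For every $\theta(0)\in H$, almost surely there is $v(0)\in\DD$ such that, for the force \eqref{eq:random},
\begin{enumerate}
\item the solution of the linearized equation satisfies $\|v(jT)\|_{L^2}\ge c\,(3/2)^j$ for some $c>0$ and all large $j$;
\item for all small $\eps>0$, the solution $\theta^\eps$ with datum $\theta(0)+\eps v(0)$ satisfies $\sup_{t\ge0}\|\theta^\eps(t)-\theta(t)\|_{L^2}\ge\delta$.
\end{enumerate}
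\end{theorem}

\begin{remark}
Forcing only the modes $|k|=1$ would not do, as Marchioro \cite{Ma} observed for $\gamma=2$. In that case $\|\theta\|_0^2-\|\theta\|_{-\gamma/2}^2$ is affected neither by $N$ nor by $f$, so it decays exponentially, and all solutions converge to one another.
\end{remark}

\section{The linearized equation as a control system}\label{sec:lin}

Let $\mathcal P_\delta$ be the closure in $\mathcal S$ of the set of maps $P_f$ of duration less than $\delta$, and let
\[
\RR=\bigcap_{\delta>0}\mathcal P_\delta .
\]
Theorem~\ref{thm:approx} asserts that $\RR=\mathcal S$. Composition in $\mathcal S$ is continuous in each factor separately, by the chain rule and uniform continuity near compact sets. Hence $\mathcal P_\delta\circ\mathcal P_{\delta'}\subset\mathcal P_{\delta+\delta'}$, and $\RR$ is a closed semigroup. Moreover,
\begin{equation}\label{eq:rule}
\text{if }A_\tau,A'_\tau\in\RR\text{ and }A_\tau\circ S_\tau\circ A'_\tau\to F\text{ as }\tau\to0,\text{ then }F\in\RR .
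\end{equation}
For a sequence of continuous linear maps, pointwise convergence implies convergence in $\mathcal S$, by the Banach--Steinhaus theorem.

We recall that for $s\ge3$
\begin{equation}\label{eq:KP}
\|N(a,b)\|_s\le C_s\|a\|_s\|b\|_{s+1},\qquad|\langle N(a,b),b\rangle_s|\le C_s\|a\|_s\|b\|_s^2 .
\end{equation}
With $K\times k=K_1k_2-K_2k_1$, a direct computation gives
\begin{equation}\label{eq:c}
L_{e_K}e_k=c(K,k)\,e_{k+K},\qquad c(K,k)=(K\times k)\big(|k|^{-\gamma}-|K|^{-\gamma}\big).
\end{equation}
In particular $N(h,h)=0$ for $h\in V_K$.

\begin{lemma}\label{lem:short}
The set $\RR$ contains the translation $\theta\mapsto\theta+\zeta$ for every trigonometric polynomial $\zeta$. It also contains $e^{tL_h}$ for all $t\in\R$, all $K$, and all $h\in V_K$.
\end{lemma}

\begin{proof}
Consider, for $0\le\sigma\le1$, the equation
\begin{equation}\label{eq:w}
\partial_\sigma w=L_{h_\tau}w+b_\tau(\sigma)+\tau\big(N(w,w)-\Lambda^\gamma w\big),
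\end{equation}
where $h_\tau\to h$ in $\DD$ and $b_\tau\to b$ in $C([0,1];\DD)$ as $\tau\to0$. By \eqref{eq:KP},
\[
\tfrac d{d\sigma}\|w\|_s\le C(1+\|w\|_s)+C\tau\|w\|_s^2 .
\]
Hence, for data in a compact set and for each $s$, the solution is bounded in $H^s$ when $\tau$ is small. Its derivatives with respect to the datum solve linear equations whose sources are quadratic in lower derivatives, so they are bounded as well. The differences between these functions and their counterparts for $\tau=0$ solve the limiting linear equations with sources tending to zero. Thus the time one map of \eqref{eq:w} converges in $\mathcal S$ to that of $\partial_\sigma w=L_hw+b$. We apply this three times, with $t=\tau\sigma$.

(a) Let $\zeta\in V_{(1,0)}\oplus V_{(1,1)}$, and let $\chi\in C_c^\infty(0,1)$ have integral one. The control $\tau^{-1}\chi(t/\tau)\zeta$ gives \eqref{eq:w} with $h_\tau=0$ and $b_\tau=\chi\zeta$. So translation by $\zeta$ is in $\RR$.

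(b) Let $Z$ be the vector space of those $\zeta$ for which the translations by all multiples of $\zeta$ lie in $\RR$. For $\zeta\in Z$ and $f=0$, the function $w=\theta-\tau^{-1/2}\zeta$ solves \eqref{eq:w} with
\[
h_\tau=\tau^{1/2}\zeta,\qquad b_\tau=N(\zeta,\zeta)-\tau^{1/2}\Lambda^\gamma\zeta .
\]
By \eqref{eq:rule}, translation by $N(\zeta,\zeta)$ is in $\RR$. If $V_k,V_l\subset Z$, we take $\zeta=\zeta_k+\zeta_l$ with $\zeta_k\in V_k$ and $\zeta_l\in V_l$, and find that $L_{\zeta_k}\zeta_l\in Z$. By \eqref{eq:c} these functions span $V_{k+l}\oplus V_{k-l}$, provided that $k$ and $l$ are not parallel and $|k|\ne|l|$.

From $(1,0)$ and $(1,1)$ we thus obtain $(0,1)$ and $(2,1)$, then $(2,0)=(2,1)-(0,1)$, and then $(1,-1)=(2,0)-(1,1)$. Adding unit coordinate vectors repeatedly to $(\pm1,\pm1)$ gives every $k$ off the axes, and one more step gives every $k$ on the axes. Hence $Z$ contains all trigonometric polynomials.

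(c) For $h\in V_K$ and $f=0$, the function $w=\theta-\tau^{-1}h$ solves \eqref{eq:w} with $h_\tau=h$ and $b_\tau=-|K|^\gamma h$. Since $L_hh=0$, the limiting map is $w\mapsto e^{L_h}w-|K|^\gamma h$. We conclude by \eqref{eq:rule} and (b), replacing $h$ by $th$.
\end{proof}

The operators $L_h$ couple infinitely many pairs of modes. To tell the pairs apart we first produce a dispersion relation.

\begin{lemma}\label{lem:disp}
Let $p$ be a real cubic form on $\R^2$. Then the Fourier multiplier $U_pe_k=\exp\big(ip(k)|k|^{-\gamma}\big)e_k$ belongs to $\RR$.
\end{lemma}

\begin{proof}
Let $A=L_{\cos K\cdot x}$ and $B=L_{\sin K\cdot x}$. By \eqref{eq:c}, $[A,B]e_k=\frac i2d_K(k)e_k$, where
\[
d_K(k)=(K\times k)^2\big(|k|^{-\gamma}-|K|^{-\gamma}\big)\big(|k+K|^{-\gamma}-|k-K|^{-\gamma}\big)
\]
and $d_K(k)=0$ if $K\times k=0$. This symbol is real and odd, so $e^{t[A,B]}$ is an isometry of each $H^s$. Let $C_\eps=e^{\eps A}e^{\eps B}e^{-\eps A}e^{-\eps B}\in\RR$. We claim that
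\begin{equation}\label{eq:stab}
\|C_\eps v\|_s\le(1+C_s\eps^2)\|v\|_s .
\end{equation}
Take adjoints in $H^s$. The operators $A$ and $B$ are pseudo-differential of order one, while $A+A^*$ and $B+B^*$ have order zero. If $Q$ is pseudo-differential of order zero, then so is $QA+A^*Q=[Q,A]+(A+A^*)Q$. Differentiating twice in $\eps$, we therefore get
\[
\langle Qe^{\eps A}v,e^{\eps A}v\rangle_s=\langle Qv,v\rangle_s+\eps\langle(QA+A^*Q)v,v\rangle_s+O(\eps^2)\|v\|_s^2,
\]
and similarly for $B$. We apply this to the four factors of $C_\eps$ in turn, starting from $Q=I$. The terms of order $\eps$ cancel, which proves \eqref{eq:stab}.

By Taylor's formula, $\|(C_\eps-e^{\eps^2[A,B]})v\|_s\le C\eps^3\|v\|_{s+4}$. With $\eps^2=t/j$, a telescoping sum and \eqref{eq:stab} give $C_\eps^j\to e^{t[A,B]}$ as $j\to\infty$. Exchanging $A$ and $B$ covers $t<0$.

The real odd symbols $d$ such that the multiplier $e^{itd}$ is in $\RR$ for all $t$ form a vector space, which is closed under pointwise limits of sequences. It contains each $d_K$. For $\kappa\in\mathbb Z^2\setminus\{0\}$,
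\[
\lim_{j\to\infty}j^{\gamma-1}d_{j\kappa}(k)=-2\gamma|\kappa|^{-\gamma-2}\,|k|^{-\gamma}(\kappa\times k)^2(\kappa\cdot k).
\]
Since $4\sin^2\phi\cos\phi=\cos\phi-\cos3\phi$, the forms $(\kappa\times k)^2(\kappa\cdot k)$ span all cubic forms in $k$.
\end{proof}

Let $\mathfrak g$ be the set of linear operators $X$ on $\DD$ which satisfy
\begin{equation}\label{eq:adm}
\|Xv\|_s\le C_s\|v\|_{s+1},\qquad|\langle Xv,v\rangle_s|\le C_s\|v\|_s^2\qquad(s\ge3),
\end{equation}
and for which $e^{tX}\in\RR$ for all real $t$. The bounds \eqref{eq:adm} ensure that the group $e^{tX}$ exists and has norm at most $e^{C_s|t|}$ on $H^s$. The set $\mathfrak g$ contains $L_h$ for $h\in V_K$, and it has three further properties.
\begin{itemize}
\item It is a vector space, since $(e^{tX/j}e^{tY/j})^j\to e^{t(X+Y)}$ by the telescoping argument above.
\item It is invariant under conjugation by $U_p$, which preserves the constants in \eqref{eq:adm}.
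\item If $X_j\in\mathfrak g$ satisfy \eqref{eq:adm} with the same constants and $X_j\to X$ pointwise, then $X\in\mathfrak g$. This follows from
\[
e^{tX_j}-e^{tX}=\int_0^te^{(t-s)X_j}(X_j-X)e^{sX}\,ds .
\]
\end{itemize}

For $l\ne\pm k$ and $a\in\mathbb C$, let $E_{lk}(a)$ be the real operator which sends $e_k$ to $ae_l$, sends $e_{-k}$ to $\bar ae_{-l}$, and annihilates all other modes.

\begin{lemma}\label{lem:pair}
If $k$ and $q$ are not parallel and $a\in\mathbb C$, then $\mathfrak g$ contains
\[
X_{k,q}(a)=\alpha_{k,q}E_{qk}(a)-\alpha'_{k,q}E_{kq}(\bar a),
\]
where $\alpha_{k,q}=|k|^{-\gamma}-|q-k|^{-\gamma}$ and $\alpha'_{k,q}=|q|^{-\gamma}-|q-k|^{-\gamma}$.
\end{lemma}

\begin{proof}
Put $\tilde l=l|l|^{-\gamma/3}$, so that $p(l)|l|^{-\gamma}=p(\tilde l\,)$. The map $l\mapsto\tilde l$ is odd and injective. Suppose that $l$ and $l'$ are not parallel and that
\begin{equation}\label{eq:res}
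p(\tilde l')-p(\tilde l\,)=\pm\big(p(\tilde q)-p(\tilde k)\big)
\end{equation}
for every cubic form $p$, with a fixed sign. Evaluations of cubic forms at four or fewer pairwise non-parallel vectors are linearly independent. It follows that $\{l',-l\}=\pm\{q,-k\}$, that is,
\begin{equation}\label{eq:four}
(l',l)\in\{(q,k),\ (k,q),\ (-q,-k),\ (-k,-q)\}.
\end{equation}
Avoiding countably many hyperplanes, we may thus fix one form $p$ with two properties: $\omega=p(\tilde q)-p(\tilde k)$ is not zero, and for non-parallel $l,l'$ the relation \eqref{eq:res} holds only in the cases \eqref{eq:four}.

Let $K=q-k$ and $h=ae_K+\bar ae_{-K}$, and consider
\[
X^{(j)}=\frac2j\int_0^j\cos(\omega t)\,U_{-tp}L_hU_{tp}\,dt .
\]
These operators are limits of Riemann sums which satisfy \eqref{eq:adm} with constants independent of $j$. So they lie in $\mathfrak g$. The entry of $L_h$ from $e_l$ to $e_{l'}$ vanishes when $l$ and $l'$ are parallel. In $X^{(j)}$ it is multiplied by a factor which tends to $1$ if \eqref{eq:res} holds, and to $0$ otherwise. Hence $X^{(j)}$ converges pointwise to
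\[
c(K,k)E_{qk}(a)+c(-K,q)E_{kq}(\bar a)=(K\times k)X_{k,q}(a).\qedhere
\]
\end{proof}

Let $E_r$ be the sum of the planes $V_k$ with $|k|\le r$, and let $\Pi_r$ be the orthogonal projection onto $E_r$.

\begin{proposition}\label{prop:linear}
For every $r$ and every linear map $A:E_r\to E_r$ we have $A\Pi_r\in\RR$.
\end{proposition}

\begin{proof}
By the commutator formula for matrix exponentials, the elements of $\mathfrak g$ which involve only finitely many modes form a Lie algebra. Let $k,l,q$ be pairwise non-parallel. Then $\mathfrak g$ contains
\[
[X_{l,q}(1),X_{k,q}(a)]=-\alpha_{k,q}\alpha'_{l,q}E_{lk}(a)+\alpha'_{k,q}\alpha_{l,q}E_{kl}(\bar a).
\]
Let $|q|\to\infty$ with $q/|q|\to e$, where $e\cdot k=0$ and hence $e\cdot l\ne0$. We have
\[
\alpha_{k,q}\to|k|^{-\gamma},\qquad|q|^{\gamma+1}\alpha'_{k,q}\to-\gamma\,k\cdot e,
\]
and the same with $l$ in place of $k$. Multiplying the commutator by $|q|^{\gamma+1}$ and passing to the limit gives $E_{lk}(a)\in\mathfrak g$. The operators $E_{lk}(a)$ and $E_{l,-k}(a)$ span all real linear maps from $V_k$ to $V_l$.

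Commutators through a third plane now give every off-diagonal matrix unit in the basis of sines and cosines. Their exponentials generate the special linear group. So $\RR$ contains every map of determinant one on a finite sum of planes, extended by the identity.

Let $A$ be invertible on $E_r$. Fix a $2\times2$ matrix of determinant $1/\det A$, and let it act on $V_q$ with $|q|>r$. The resulting maps are in $\RR$, and as $|q|\to\infty$ they converge pointwise on $\DD$ to $A\Pi_r+I-\Pi_r$. By closure, this map is in $\RR$ for every $A$, invertible or not. We apply this on $E_{r'}$ to the matrix $A\Pi_r$. Then $A\Pi_r+I-\Pi_{r'}\in\RR$, and we let $r'\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:approx}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Call a smooth map $G:\R^m\to\R^{m'}$ \emph{realizable} if $J\circ G\circ\ell\circ\Pi_r\in\RR$ for all $r$ and all linear maps $\ell:E_r\to\R^m$ and $J:\R^{m'}\to E_r$. Realizable maps are closed under composition and under $C^\infty_{\rm loc}$ limits. By Lemma~\ref{lem:short} and Proposition~\ref{prop:linear}, affine maps are realizable.

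We show that $\xi\mapsto(\xi,\xi_i\xi_j)$ is realizable for any $1\le i,j\le m$. Encode $\xi$ linearly as
\[
\theta_\xi=\xi_i\cos x_1+\sum_{\nu=1}^m\xi_\nu\cos(\nu+1)x_2 .
\]
The function $S_\tau\theta_\xi$ is smooth in $(\tau,\xi)$ for $\tau\ge0$. Its coefficient of $\cos(\nu+1)x_2$ is $\xi_\nu+O(\tau)$. Its coefficient of $\sin x_1\sin(j+1)x_2$ vanishes at $\tau=0$, and computing $N(\theta_\xi,\theta_\xi)$ shows that it equals
\[
\tau\big((j+1)-(j+1)^{1-\gamma}\big)\xi_i\xi_j+O(\tau^2).
\]
The constant in parentheses is not zero, and both expansions hold in $C^\infty_{\rm loc}$ with respect to $\xi$. Reading off these coefficients, and dividing the last one by $\tau$ times that constant, is a linear operation. Proposition~\ref{prop:linear} and \eqref{eq:rule} give the claim.

Every polynomial map is a composition of such maps and affine maps. By the Weierstrass theorem, all smooth maps are realizable. Hence $\Pi_r\circ F\circ\Pi_r\in\RR$ for every $F\in\mathcal S$. Since $\Pi_r\to I$ uniformly on compact subsets of $\DD$, these maps converge to $F$.
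\end{proof}

For dynamics we need approximation on balls of $H$, which are not compact. The dissipation provides it. From now on $E$ is the span of finitely many of the functions $\cos k\cdot x$ and $\sin k\cdot x$, and $\Pi$ is the orthogonal projection onto $E$.

\begin{proposition}\label{prop:ball}
Let $R>0$. Then $\Pi S_\tau\to\Pi$ in $C^2(B_R;H)$ as $\tau\to0$. Moreover, for every smooth $G:E\to E$ and every $\eps>0$ there is a control $f$ with $\|P_f-G\circ\Pi\|_{C^2(B_R;H)}<\eps$.
\end{proposition}

\begin{proof}
On a time interval depending only on $R$, solutions with data in $B_R$ are bounded in $H^3$. For $j\le3$, their $j$-th variations in unit directions of $H$ are bounded in $H^{3-j}$. Indeed, these variations solve the linearized equation with sources bounded in $H^{3-j}$. The time derivatives of all these functions are bounded in $H^{-2}$, which proves the first assertion.

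Each $H^s$ energy estimate also controls the norm in $L^2_tH^{s+1/2}$, so it can be restarted half a derivative higher after an arbitrarily short time. We do this first for the solution and then for its variations in order. It follows that for fixed small $\tau>0$ the sets
\[
\{d^jS_\tau(\theta;v_1,\dots,v_j):\ \theta\in B_R,\ \|v_i\|\le1\},\qquad j\le3,
\]
are bounded, and hence relatively compact, in $\DD$. In particular $S_\tau$ is $C^2$ on $B_R$. So is every $P_f$, since a control vanishes near $t=0$.

Choose $\tau$ so that $G\circ\Pi\circ S_\tau$ is within $\eps/2$ of $G\circ\Pi$ in $C^2(B_R;H)$. By Theorem~\ref{thm:approx} and the chain rule, there is a control $f'$ such that $P_{f'}\circ S_\tau$ is within $\eps/2$ of $G\circ\Pi\circ S_\tau$. We take $P_f=P_{f'}\circ S_\tau$.
\end{proof}

\section{Global dynamics for the forced QG equation}\label{sec:global}

Proposition~\ref{prop:ball} does not yet describe all solutions. The control grows with $R$, and so does the absorbing ball given by \eqref{eq:energy}, which may be much larger than $B_R$. We break this circle by inserting a long waiting period. During it the force stays bounded independently of the length of the wait, while $\Pi\theta$ is remembered.

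\begin{lemma}\label{lem:memory}
For every $\eps>0$ there is $M$ with the following property. For every $T_0$ there is a control $f$ of duration at least $T_0$ such that
\[
\sup_t\|f(t)\|_0\le M,\qquad\|P_f-\Pi\|_{C^1(B_3;H)}<\eps .
\]
\end{lemma}

\begin{proof}
We contract the solution many times and then expand it as many times, correcting the accumulated linear error at each step. Let $\eta>0$ be small. The constants $C$ below are absolute.

The affine maps $\theta\mapsto A(\Pi\theta-z)$, with $A\in\mathcal L(E)$, $\|A\|\le4$, $z\in E$ and $\|z\|\le1$, form a compact family. By Proposition~\ref{prop:ball} there is a \emph{finite} set of controls such that each of these maps is within $\eta$ in $C^2(B_{10};H)$ of one of the corresponding maps $P_f$. Let $M$ bound the $L^2$ norms of these controls. Their durations are bounded below. It therefore suffices to find, for every $J$, a composition of $2J$ of these maps which is within $C\eta$ of $\Pi$ in $C^1(B_3;H)$.

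Set $\rho_i=2^{-\min(i,2J-i)}$ for $0\le i\le2J$, and $\lambda_i=\rho_{i+1}/\rho_i\in\{\frac12,2\}$. Note that $\sum\rho_i\le4$. Let $z_0=0$, and let $Y_0:E\to H$ be the inclusion. Suppose that we have $z_i\in H$ and $Y_i\in\mathcal L(E,H)$ with
\begin{equation}\label{eq:ind}
\|z_i\|\le\eta,\qquad\|Y_i-Y_0\|\le3\eta .
\end{equation}
Choose a map $Q_i$ from our finite set within $\eta$ of $\theta\mapsto\lambda_i(\Pi Y_i)^{-1}\Pi(\theta-z_i)$, and put
\[
z_{i+1}=Q_i(z_i),\qquad W_i=\lambda_i^{-1}DQ_i(z_i),\qquad Y_{i+1}=W_iY_i .
\]
Then $\|W_i-(\Pi Y_i)^{-1}\Pi\|\le2\eta$. Hence \eqref{eq:ind} holds for $i+1$ if $\eta\le1/6$.

Every $v\in H$ can be written as $v=Y_i\xi+y$, with $\xi=(\Pi Y_i)^{-1}\Pi v$ and $\Pi y=0$. We have $W_iv=Y_{i+1}\xi+W_iy$ and $\|W_iy\|\le2\eta\|y\|$. Therefore
\[
W_iv=Y_{i+1}\xi'+y',\qquad\Pi y'=0,\qquad\|\xi'-\xi\|+\|y'\|\le C\eta\|y\| .
\]
Iterating and summing a geometric series, we obtain
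\begin{equation}\label{eq:prod}
\|W_i\cdots W_l-\Pi\|\le C\eta\qquad\text{for all }l\le i .
\end{equation}

Let $\mathcal Q_i=Q_{i-1}\circ\dots\circ Q_0$ and $\Gamma_i(\theta)=\rho_i^{-1}D\mathcal Q_i(\theta)$, so that $\mathcal Q_i(0)=z_i$ and $\Gamma_0=I$. Assume that $\|\Gamma_l\|\le2$ on $B_3$ for all $l\le i$. Then $\|\mathcal Q_l(\theta)-z_l\|\le6\rho_l$ on $B_3$. Since $\|D^2Q_l\|\le\eta$ on $B_{10}$, we get
\[
\|\Gamma_{l+1}-W_l\Gamma_l\|\le24\eta\rho_l .
\]
The discrete Duhamel formula, \eqref{eq:prod} and $\sum\rho_l\le4$ give $\|\Gamma_{i+1}-\Pi\|\le C\eta$ on $B_3$. For small $\eta$ this closes the induction. Since $\rho_{2J}=1$ and $\|z_{2J}\|\le\eta$, the map $\mathcal Q_{2J}$ is as required.
\end{proof}

\begin{proposition}\label{prop:global}
Let $G:E\to E$ be smooth with $\sup\|G\|<1$, and let $\eps>0$. There are a control $f$ and $R>0$ such that
\begin{enumerate}
\item $\|P_f-G\circ\Pi\|_{C^1(B_2;H)}<\eps$;
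\item $\|P_f\theta\|_0\le\frac12\|\theta\|_0+R$ for all $\theta\in H$;
\item $P_f\theta\in B_1$ whenever $\|\theta\|_0\le3R$.
\end{enumerate}
In particular, if $\eps<1-\sup\|G\|$, then every orbit of $P_f$ enters $B_1$ and remains there.
\end{proposition}

\begin{proof}
We take $P_f=P_{f'}\circ S_\tau\circ Q$, and the order of the choices matters.

First, by Proposition~\ref{prop:ball}, we fix $\tau>0$ and $\eps'\in(0,1)$ such that
\[
\|Q-\Pi\|_{C^1(B_2;H)}<\eps'\quad\Longrightarrow\quad\|G\circ\Pi\circ S_\tau\circ Q-G\circ\Pi\|_{C^1(B_2;H)}<\eps/2 .
\]
Let $M$ be given by Lemma~\ref{lem:memory} for $\eps'$. By \eqref{eq:smoothing}, there is $R'$ such that $S_\tau$ maps both $B_3$ and $\{\|\theta\|_0\le M+1\}$ into $B_{R'}$.

Next we choose $f'$ with $P_{f'}$ very close to $G\circ\Pi$ in $C^1(B_{R'};H)$. We require that $P_{f'}(B_{R'})\subset B_1$, and that (1) holds for every $Q$ as above. Put $R=1+M+\int\|f'(t)\|_0\,dt$.

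Finally we take $Q$ from Lemma~\ref{lem:memory}, with $e^{T_0}=3R$. By \eqref{eq:energy},
\[
\|Q\theta\|_0\le\frac{\|\theta\|_0}{3R}+M .
\]
This gives (2), by \eqref{eq:energy} again. It also gives (3), because $\|\theta\|_0\le3R$ implies $S_\tau Q\theta\in B_{R'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Identify $\R^n$ isometrically with a space $E\subset H$ as above. By the disc theorem \cite[Chapter 8]{H}, $g$ extends to a diffeomorphism of $E$ which is linear outside a compact set. We denote the extension again by $g$. Choose $1<r_1<r_2<\sqrt3$ such that $g$ maps the closed ball of radius $r_2$ into the interior of $\BB$. Let $0\le\chi_1,\chi_2\le1$ be smooth cutoffs on $E$. We take $\chi_1=1$ on $\BB$, with support in $\{|\xi|<r_1\}$, and $\chi_2=1$ on $\{|\xi|\le r_1\}$, with support in $\{|\xi|<r_2\}$.

Apply Proposition~\ref{prop:global} to $G=\chi_2g$, with a small $\eta$ in place of $\eps$. On the cylinder $\mathcal Z=\{\xi+y:\ \xi\in E,\ \Pi y=0,\ \|y\|\le1\}$ define
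\[
\Phi(\xi+y)=g(\xi)+\chi_1(\xi)\big(P_f(\xi+y)-g(\xi)\big).
\]
Then $\Phi=P_f$ on $B_1$ and, more generally, wherever $\xi\in\BB$. Moreover $\|\Phi-g\circ\Pi\|_{C^1(\mathcal Z)}\le C\eta$. Here and below $C$ depends only on $g$.

We use Hadamard's graph transform. Let $\sigma:E\to\ker\Pi$ have supremum and Lipschitz constant at most one. The map $\xi\mapsto\Pi\Phi(\xi+\sigma(\xi))$ is a small Lipschitz perturbation of $g$, so it has an inverse with Lipschitz constant at most $C$. Hence $\Phi$ maps the graph of $\sigma$ onto the graph of a function whose supremum and Lipschitz constant are at most $C\eta$. This operation contracts the supremum distance by the factor $C\eta$. Its fixed point $\sigma$ is $C^1$, by the fiber contraction argument of \cite{HPS}. Put
\[
\iota(\xi)=\xi+\sigma(\xi),\qquad\tilde g=\Pi\circ\Phi\circ\iota .
\]
Then $\tilde g$ is a diffeomorphism of $E$ within $C\eta$ of $g$ in $C^1$, and $\Phi\circ\iota=\iota\circ\tilde g$. This proves (1).

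For $\theta\in\mathcal Z$ write $\Phi^j\theta=\xi_j+y_j$. Comparing $\Phi(\xi_j+y_j)$ with $\Phi(\iota(\xi_j))$, we find
\[
\|y_{j+1}-\sigma(\xi_{j+1})\|+|\xi_{j+1}-\tilde g(\xi_j)|\le C\eta\,\|y_j-\sigma(\xi_j)\| .
\]
Since $\tilde g^{-1}$ has Lipschitz constant at most $C$, the limit $\pi(\theta)=\lim_j\tilde g^{-j}(\xi_j)$ exists uniformly on $\mathcal Z$, and
\begin{equation}\label{eq:phase}
\|\Phi^j\theta-\iota(\tilde g^{\,j}\pi(\theta))\|\le C(C\eta)^j .
\end{equation}
Every orbit of $P_f$ enters $B_1$, and from then on it is an orbit of $\Phi$ whose projections $\xi_j$ stay in a compact subset of the interior of $\BB$. Thus \eqref{eq:phase} gives (2).
\end{proof}

To transfer instability back to the initial time we need backward uniqueness, which we prove by the usual log-convexity argument.

\begin{lemma}\label{lem:dense}
For any solution $\theta\in C([0,T];H)$ with a smooth force, the solution operator $v(0)\mapsto v(T)$ of the linearized equation has dense range in $H$.
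\end{lemma}

\begin{proof}
Suppose that a functional annihilates the range. Let $\varphi(s)$ solve the adjoint equation, in the reversed time $s=T-t$, with this functional as datum. Then $\varphi(T)=0$, the function $\varphi$ is smooth for $0<s<T$, and
\[
\partial_s\varphi+\Lambda^\gamma\varphi=u\cdot\nabla\varphi+\mathcal K\varphi ,
\]
where $\mathcal K$ is bounded on $L^2$ uniformly in $s$. As long as $\varphi\ne0$, let $q=\|\varphi\|_{\gamma/2}^2/\|\varphi\|_0^2$. Then
\[
\tfrac12\|\varphi\|_0^2\,q'=-\|(\Lambda^\gamma-q)\varphi\|_0^2+\langle\Lambda^\gamma\varphi,u\cdot\nabla\varphi\rangle_0+\langle(\Lambda^\gamma-q)\varphi,\mathcal K\varphi\rangle_0 .
\]
Since $u$ is divergence free, a commutator estimate bounds the middle term by $C\|u\|_3\|\varphi\|_{\gamma/2}^2$. Hence $q'\le C(1+q)$. Also $(\log\|\varphi\|_0)'\ge-q-C$. So if $\varphi(s)\ne0$ for some $s\in(0,T)$, then $\varphi(T)\neq0$. It follows that $\varphi\equiv0$, and the functional vanishes.
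\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strange}]
Plykin \cite{Pl} constructed an embedding of a disc into its interior whose chain recurrent set consists of three sources and a connected one dimensional hyperbolic attractor. Let $g$ be the product of $m$ copies of this map, restricted to a smooth ball which contains its image. The chain recurrent set of $g$ is hyperbolic and contains exactly one attractor. By the $\Omega$-stability theorem \cite{Sh}, the same is true of every $\tilde g$ which is $C^1$ close to $g$. The attractor $\mathcal A$ of $\tilde g$ is conjugate to that of $g$, and its basin is open and dense in $\BB$.

Apply Theorem~\ref{thm:main}. The directions transverse to $\iota(\BB)$ are contracted by the factor $C\eta$, so $\iota(\mathcal A)$ is a hyperbolic attractor of $P_f$. Its basin is open, by \eqref{eq:phase} and the continuity of $\pi$.

To see that the basin is dense, let $\mathcal U\subset H$ be open and let $\theta\in\mathcal U$. Choose $j$ so that $P_f^j\theta$ is interior to $B_1$ and $\pi(P_f^j\theta)$ is interior to $\BB$. By Lemma~\ref{lem:dense} there is a small $n$-disc $D\subset\mathcal U$ through $\theta$, with $n=2m$, such that the images under $P_f^j$ of two distinct points of $D$ differ by a nonzero vector $v$ with $\|v-\Pi v\|\le\|\Pi v\|$. The map $\Phi$ preserves this property of differences, and it reduces $\|\Pi v\|$ at most by a factor $C$. By \eqref{eq:phase}, two such points have different images under $\pi$ when $\eta$ is small. So $\pi\circ P_f^j$ is continuous and injective on $D$. By invariance of domain its image has an interior point in $\BB$, and therefore meets the basin of $\mathcal A$.
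\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Let $E=V_{(1,0)}$, identified isometrically with $\mathbb C$. On $E$ the norms of $H$ and $L^2$ agree, and spatial translations act by rotations. Let $\Delta=\{|z-0.2|<0.1\}$. We choose a smooth $G:\mathbb C\to\mathbb C$ such that
\[
|G|\le\tfrac12,\qquad|G|=\tfrac12\ \text{ outside }\Delta,\qquad G(z)=\frac{z^2}{2|z|^2}\ \text{ for }|z|\ge0.4 .
\]
For instance, let $\chi$ be a cutoff equal to $1$ for $|z|\le0.3$ and to $0$ for $|z|\ge0.4$. Put $w=z-0.2\chi(z)$, and multiply $w^2/(2|w|^2)$ by a cutoff which vanishes near $z=0.2$ and equals one outside $\Delta$.

Apply Proposition~\ref{prop:global} with a small $\eta$ in place of $\eps$. The map from time $jT$ to time $(j+1)T$ is the conjugate $P_{a_j}$ of $P_f$ by the translation $a_j$. It satisfies the conclusions of that proposition, with $G$ replaced by its conjugate $G_{a_j}$ under a uniformly distributed rotation. Hence $\theta(jT)\in B_1$ from a deterministic time on.

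The set $\mathcal N=\{\theta\in B_1:\ 0.45<|\Pi\theta|<0.55\}$ is mapped into itself by every $P_a$. If $\theta(jT)\in B_1$, then $\theta((j+1)T)\in\mathcal N$ unless the rotated point $\Pi\theta(jT)$ falls in $\Delta$. Given the past, this exception has probability at most $1/2$. So almost surely $\theta(j_0T)\in\mathcal N$ for some $j_0$.

For $\theta\in\mathcal N$ let $e(\theta)=i\Pi\theta/|\Pi\theta|$, and consider the cone
\[
\mathcal C_\theta=\{v:\ \|v\|<2|\langle v,e(\theta)\rangle_3|\}.
\]
We have
\[
D(G_a\circ\Pi)(\theta)v=|\Pi\theta|^{-1}\langle v,e(\theta)\rangle_3\;e(G_a\Pi\theta),\qquad|\Pi\theta|^{-1}>1.8 .
\]
For small $\eta$ it follows that $DP_a(\theta)$ maps $\mathcal C_\theta$ into $\mathcal C_{P_a\theta}$, and multiplies the modulus of the component along $e$ by at least $3/2$. For small $\delta$ the same is true of the map $v\mapsto P_a(\theta+v)-P_a(\theta)$ on $\mathcal C_\theta\cap B_{2\delta}$.

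By Lemma~\ref{lem:dense} there is $v(0)\in\DD$ with $v(j_0T)\in\mathcal C_{\theta(j_0T)}$, and (1) follows. For small $\eps$ the difference $\theta^\eps(j_0T)-\theta(j_0T)$ lies in the same cone. It then stays in the cones and grows until its norm exceeds $2\delta$. At that time its component along $e$, and hence its $L^2$ norm, exceeds $\delta$. This proves (2).
\end{proof}

\end{document}
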